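\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Subconvex bounds for triple products]{Subconvex bounds for triple products on Hermitian locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70, Secondary 11F55, 11F72, 32M15, 32N15, 43A90.}
\keywords{bounded symmetric domains, triple products, subconvexity, Berezin transform, spherical functions}

\begin{document}

\begin{abstract}
Let $\Sigma=\Gamma\backslash D$ be a compact quotient of an irreducible bounded symmetric domain and let $f$ be a holomorphic automorphic form on $\Sigma$. We study the coefficients of the pointwise squared norm of $f$ in a basis of joint eigenfunctions of the invariant differential operators. A mean value estimate gives the convexity bound for these triple products. We improve this bound by a power of the eigenvalue, in every dimension and rank, for every cocompact lattice, and uniformly in the spectral parameter. When $D$ is the unit ball of $\mathbb C^n$, we lower the convexity exponent $2n$ to $2n-1+\frac1{2n+1}$.
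\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\mathbb C^n$ be an irreducible bounded symmetric domain of rank $r$ and genus $p$, in its Harish-Chandra realization. Its Bergman kernel is a constant multiple of $h(z,w)^{-p}$, where $h$ is the Jordan triple determinant. For the unit ball $\mathbb B^n$ one has $r=1$, $p=n+1$ and $h(z,w)=1-z\cdot\overline w$. Let $\Gamma$ be a cocompact lattice in the identity component $G$ of $\operatorname{Aut}(D)$, and put $\Sigma=\Gamma\backslash D$. By an \emph{automorphic form of weight $s>0$} we mean a holomorphic function $f\not\equiv0$ on $D$ such that $|f(z)|^2h(z,z)^s$ is $\Gamma$-invariant. For instance, a nonzero section of $K_\Sigma^{\otimes m}$ has weight $mp$. Choose an orthonormal basis $\{\phi_j\}$ of $L^2(\Sigma)$ consisting of joint eigenfunctions of the invariant differential operators, and write
\[
|f(z)|^2h(z,z)^s=\sum_j c_j\phi_j(z).
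\]
The numbers $c_j$ are the triple products of $f$, $\overline f$ and $\overline{\phi_j}$.

Triple products decay exponentially with the frequency of $\phi_j$, and the difficulty is to find the polynomial factor in front of the exponential. Mean value estimates were obtained by Good \cite{Good} for holomorphic forms on the disc. For products of eigenfunctions they are due to Sarnak \cite{Sarnak} and Bernstein--Reznikov \cite{BR1,BR2}, and Kr\"otz--Stanton \cite{KS} carried the method of analytic continuation over to other semisimple groups. Dropping all but one term from a sharp mean value estimate gives the \emph{convexity bound}. The \emph{subconvexity problem} asks for a power saving over it. On arithmetic Riemann surfaces this is a case of the subconvexity problem for triple product $L$-functions, by Watson's formula \cite{Watson}.

Bernstein and Reznikov \cite{BR3} obtained such a saving for eigenfunctions on any compact hyperbolic surface. Venkatesh \cite{Venkatesh} and Michel--Venkatesh \cite{MV} treated triple products for $\mathrm{GL}_2$ over number fields. The Weyl exponent was reached by Blomer--Jana--Nelson \cite{BJN} in the arithmetic case, and by Adve et al.\ \cite{Adve} for holomorphic forms on any compact hyperbolic surface. These results all concern forms of $\mathrm{SL}_2$. Subconvex bounds in higher rank, such as those of Nelson \cite{Nelson}, deal with other periods and depend on Hecke operators. To our knowledge, no power saving for the $c_j$ was known for any $D$ of dimension $n\ge2$.

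In this article we solve the subconvexity problem for the $c_j$ for all $D$ and $\Gamma$. Let $\lambda_j\in\mathbb C^r$ be the spectral parameter of $\phi_j$ and let $\rho=(\rho_1,\dots,\rho_r)$ be the half sum of the positive roots, both normalized as in Section~\ref{prelim}. In particular $\rho_1+\dots+\rho_r=n$. Let
\[
T_j=\tau_{j,1}\ge\tau_{j,2}\ge\dots\ge\tau_{j,r}\ge1
\]
be the numbers $1+|\re\lambda_{j,k}|$ in decreasing order, and define the normalized triple products
\begin{equation}\label{Cj}
C_j:=|c_j|^2\prod_{k=1}^r\tau_{j,k}^{\,p-2s}\,e^{\pi\tau_{j,k}}.
\end{equation}
The following mean value estimate explains the normalization.

\begin{proposition}\label{mean}
For every $\epsilon>0$ and all $R_1\ge\dots\ge R_r\ge1$,
\[
\sum_{j:\ R_k\le\tau_{j,k}<2R_k\ \text{for all }k}C_j\ \ll\ R_1^{\epsilon}\prod_{k=1}^rR_k^{2\rho_k}.
\]
If $s>2p-2$, then $T^{2n-\epsilon}\ll\sum_{T_j\le T}C_j\ll T^{2n+\epsilon}$ for large $T$.
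\end{proposition}

By Weyl's law the last sum has about $T^{2n}$ terms, so the $C_j$ have size about one on average. The convexity bound is $C_j\ll T_j^\epsilon\prod_k\tau_{j,k}^{2\rho_k}$. We prove the following two theorems.

\begin{theorem}\label{main}
Let $D$ be an irreducible bounded symmetric domain, $\Gamma\subset G$ a cocompact lattice and $f$ an automorphic form of weight $s>0$. Then there is $\delta>0$ such that, for all $j$,
\[
C_j\ \ll\ T_j^{-\delta}\prod_{k=1}^r\tau_{j,k}^{2\rho_k}.
\]
\end{theorem}

The lattice need not be arithmetic. The parameter $\lambda_j$ may be non-tempered or close to a wall of the Weyl chamber, and its coordinates may have different orders of magnitude.

\begin{theorem}\label{ball}
Let $D=\mathbb B^n$, let $\Gamma\subset G$ be a cocompact lattice and let $f$ be an automorphic form of weight $s\ge1$. Then for every $\epsilon>0$ and $T^{1/(2n+1)}\le H\le T/2$,
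\[
\sum_{T-H\le\lambda_j\le T+H}C_j\ \ll\ H\,T^{2n-1+\epsilon}.
\]
In particular $C_j\ll T_j^{\,2n-1+\frac1{2n+1}+\epsilon}$.
\end{theorem}

For $n=1$ the exponent is $4/3$, the Weyl exponent of \cite{Adve}. For $n\ge2$ the saving $2n/(2n+1)$ exceeds the Weyl saving $2/3$, and it tends to $1$ as $n$ grows. We do not treat non-compact quotients or products of three eigenfunctions.

Both proofs start from the function
\[
F(z,w)=f(z)\overline{f(w)}\,h(z,w)^s
\]
on $D\times D$. It is invariant under the diagonal action of $\Gamma$ and is determined by its restriction to the diagonal. An exact weighted $L^2$ identity (Lemma~\ref{norm}) recovers $|c_j|^2$ from the spectral components of $g\mapsto F(gz,gw)$, with $z$ far from $w$. This function on $\Gamma\backslash G$ is a product of two distant translates of $f$. On such products the Casimir operator is, up to a small error, a quadratic polynomial in commuting nilpotent vector fields. We deduce that no eigenspace carries more than a polynomially small part of the product (Proposition~\ref{key}), which gives Theorem~\ref{main}.

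Norms of products of translates are computed by regrouping the four factors and applying the decay of matrix coefficients. This idea is due to Venkatesh \cite{Venkatesh}; see also \cite{MV}. Our localization of the Casimir operator takes the place of the Hecke amplifier used there. For the ball, the same regrouping gives an exact functional equation in one variable. When $n=1$ it is the crossing equation used in \cite{KMP,Adve}, and our proof of Theorem~\ref{ball} follows their strategy of testing it against a function localized in the spectrum.

\medskip
We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\ll B\ll A$. The constants may depend on $D$, $\Gamma$, $f$, $\epsilon$ and the auxiliary weight $\nu$, but not on $j$. The pairing $\langle\cdot,\cdot\rangle$ on $\mathbb C^r$ is bilinear.

\section{Preliminaries}\label{prelim}

We fix notation and state three known theorems. The basic facts on bounded symmetric domains and spherical functions can be found in \cite{FK} and \cite[Chapter IV]{Helgason}.

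Let $K\subset G$ be the stabilizer of $0$ and let $e_1,\dots,e_r$ be a Jordan frame, so that $\{\sum x_ke_k:|x_k|<1\}$ is a maximal polydisc in $D$. Put $z_t=\sum_k\tanh(t_k)e_k$. We parametrize a maximal split torus $A=\{g_t:t\in\mathbb R^r\}$ so that $g_t0=z_t$. The positive roots are $2t_k$, $t_k\pm t_l$ $(k<l)$ and $t_k$, with multiplicities $1$, $a$ and $2b$. Hence
\[
\rho_k=1+b+a(r-k),\qquad \rho_1=p-1 .
\]
The Weyl group $W$ consists of all signed permutations, and $\mathcal C=\{t_1\ge\dots\ge t_r\ge0\}$ is the closed chamber. For $t\in\mathcal C$ we have $\|\Ad g_t\|=e^{2t_1}$. If $J_g$ is the complex Jacobian determinant of $g\in G$, then
\begin{equation}\label{h}
h(gz,gw)^p=J_g(z)\,h(z,w)^p\,\overline{J_g(w)},\qquad h(z,0)=1,\qquad h(z_t,z_t)=\prod_k\cosh^{-2}t_k .
\end{equation}
Since $h$ has no zeros on $D\times D$, its real powers are well defined. The measure $d\mu=h(z,z)^{-p}dz$ is $G$-invariant. For $K$-invariant $\phi$,
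\begin{equation}\label{polar}
\int_D\phi\,d\mu=\int_{\mathcal C}\phi(z_t)\Delta(t)\,dt,\qquad
\Delta(t)=C\prod_{\alpha>0}(\sinh\alpha(t))^{m_\alpha}\ll e^{2\langle\rho,t\rangle}.
\end{equation}

Define $\mathsf A(g)\in\mathbb R^r$ by the Iwasawa decomposition $g\in Ng_{\mathsf A(g)}K$. We normalize the spherical functions $\varphi_\lambda$, $\lambda\in\mathbb C^r$, so that
\begin{equation}\label{addition}
\varphi_\lambda(g'^{-1}g)=\int_Ke^{\langle\rho+2i\lambda,\mathsf A(kg)\rangle+\langle\rho-2i\lambda,\mathsf A(kg')\rangle}\,dk .
\end{equation}
We also view $\varphi_\lambda$ as a function on $D$ and write $\varphi_\lambda(t)=\varphi_\lambda(g_t)$. Call $\lambda$ \emph{unitary} if $\varphi_\lambda$ is positive definite. The parameter $0$ is unitary. If $\lambda$ is unitary then $\varphi_\lambda$ is bounded, so $|\im\lambda_k|\le(p-1)/2$. As in the introduction, $\tau_1\ge\dots\ge\tau_r$ are the numbers $1+|\re\lambda_k|$.

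For $\nu>p-1$ choose $\gamma_\nu$ so that $d\mu_\nu=\gamma_\nu h(z,z)^\nu d\mu$ is a probability measure.

\begin{theorem}[Berezin, Unterberger--Upmeier \cite{UU}]\label{berezin}
For $\nu>p-1$ there is $C_\nu>0$ such that, for all unitary $\lambda$,
\[
B_\nu(\lambda):=\int_D\varphi_\lambda\,d\mu_\nu
=C_\nu\prod_{k=1}^r\Gamma\Big(\nu-\frac{p-1}2+i\lambda_k\Big)\Gamma\Big(\nu-\frac{p-1}2-i\lambda_k\Big).
\]
\end{theorem}

By Stirling's formula,
\begin{equation}\label{stirling}
|B_\nu(\lambda)|\asymp\prod_k\tau_k^{2\nu-p}e^{-\pi\tau_k}.
\end{equation}

\begin{theorem}[Complex convexity theorem, Gindikin--Kr\"otz \cite{GK}; see also \cite{KS}]\label{convexity}
The function $t\mapsto\mathsf A(kg_t)$ extends holomorphically to $\{t\in\mathbb C^r:|\im t_l|<\pi/4\text{ for all }l\}$, continuously in $k\in K$. For $t=iy$ in this tube, $\im\mathsf A(kg_{iy})$ lies in the convex hull of $Wy$.
\end{theorem}

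Let $X=\Gamma\backslash G$, with its invariant probability measure $dg$. We give $\Sigma$ the induced measure.

\begin{theorem}[Exponential mixing, see {\cite[Section 3]{KM}}]\label{mixing}
There are $\eta_0>0$ and $\ell\in\mathbb N$ such that for all $\phi,\psi\in C^\infty(X)$ and $g'\in G$,
\[
\int_X\phi(gg')\psi(g)\,dg-\int_X\phi\,dg\int_X\psi\,dg\ \ll\ \|\Ad g'\|^{-\eta_0}\|\phi\|_{C^\ell}\|\psi\|_{C^\ell}.
\]
\end{theorem}

Let $\mathcal H_j\subset L^2(X)$ be the closed span of the right translates of $g\mapsto\phi_j(g0)$, and let $P_j$ be the orthogonal projection onto $\mathcal H_j$. The $\mathcal H_j$ are mutually orthogonal irreducible representations, with spherical functions $\varphi_{\lambda_j}$. The Casimir operator $\Omega$ acts on the smooth vectors of $\mathcal H_j$ by a real scalar $\omega_j$.

\section{The Casimir operator on products of translates}\label{casimir}

\subsection{The lift of an automorphic form}

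On the universal cover $\widetilde G$ of $G$ the powers $J_g(z)^{s/p}$ are defined. Put
\[
u(g)=J_g(0)^{s/p}f(g0),\qquad g\in\widetilde G .
\]
If $\gamma\in\widetilde G$ lies over $\Gamma$, the holomorphic functions $J_\gamma^{s/p}\cdot(f\circ\gamma)$ and $f$ have the same modulus by \eqref{h}. So they differ by a constant factor of modulus one, and the same holds for $u(\gamma\,\cdot)$ and $u$. Since $X$ is compact, $u$ and all its left invariant derivatives are bounded. Moreover every product $g\mapsto u(gg')\overline{u(gg'')}$ is a function on $X$.

The function $F(z,w)=f(z)\overline{f(w)}h(z,w)^s$ is holomorphic in $z$ and antiholomorphic in $w$. We call such functions \emph{sesquiholomorphic}. They are determined by their restriction to the diagonal, also when they take values in a Hilbert space. In particular $F$ is $\Gamma$-invariant. By \eqref{h} and the chain rule,
\begin{equation}\label{uF}
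u(gg')\overline{u(g)}=J_{g'}(0)^{s/p}F(gg'0,g0),\qquad |J_{g'}(0)^{s/p}|=h(g'0,g'0)^{s/2}.
\end{equation}

\begin{lemma}\label{coefficient}
The function $M(g')=\int_Xu(gg')\overline{u(g)}\,dg$ is positive definite on $\widetilde G$, and $M(g')\ll\|\Ad g'\|^{-s/2}$.
\end{lemma}

\begin{proof}
We have $M(g''^{-1}g')=\int_Xu(gg')\overline{u(gg'')}\,dg$, which gives the first claim. The function $\int_XF(gz,gw)\,dg$ is sesquiholomorphic and constant on the diagonal, hence constant. By \eqref{uF}, $|M(g')|=M(1)\,h(g'0,g'0)^{s/2}$. Finally $h(g'0,g'0)\le4\|\Ad g'\|^{-1}$ by \eqref{h} and the Cartan decomposition.
\end{proof}

For $t\in\mathcal C$ define $U_t\in C^\infty(X)$ by
\[
U_t(g)=u(gg_t)\overline{u(g)} .
\]
These functions are uniformly bounded. The rest of this section proves the following.

\begin{proposition}\label{key}
There is $\delta_0>0$ such that $\|P_jU_t\|^2\ll e^{-\delta_0t_1}$ for all $j$ and all $t\in\mathcal C$.
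\end{proposition}

\subsection{A commutative model}

Fix $t\in\mathcal C$ with $t_1>0$ and put $\Lambda=e^{2t_1}$. Choose once and for all a basis $\{Z_i\}$ of $\mathfrak g$ with $Z_i\in\mathfrak g_{-\alpha_i}$, where each $\alpha_i$ is a root or zero, and $\alpha_1(t)=2t_1$. The dual basis with respect to the Killing form satisfies $Z^i\in\mathfrak g_{\alpha_i}$, and $\Omega=\sum_iZ_iZ^i$. Let
\[
I=\{i:\alpha_i(t)>t_1\}.
\]
Then $1\in I$. There are only finitely many possibilities for $I$, so constants may depend on it.

Every root satisfies $\alpha(t)\le2t_1$. Hence $\alpha_i+\alpha_l$ is not a root for $i,l\in I$. It follows that $\{Z_i\}_{i\in I}$ spans an abelian subalgebra of nilpotent elements, and so does $\{Z^i\}_{i\in I}$. For $x,x'\in\mathbb R^I$ put
\[
n_x=\exp\sum_{i\in I}x_iZ_i,\qquad n'_{x'}=\exp\sum_{i\in I}x'_iZ^i,\qquad
U^{x,x'}(g)=u(gg_tn_x)\,\overline{u(gn'_{x'})}.
\]
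The norms of $\Ad n_x$ and $\Ad n'_{x'}$ grow at most polynomially. By Lemma~\ref{coefficient} and Bochner's theorem there are finite positive measures $\sigma,\sigma'$ on $\mathbb R^I$ with
\[
M(n_x)=\int e^{ix\cdot\xi}\,d\sigma(\xi),\qquad \overline{M(n'_{x'})}=\int e^{ix'\cdot\xi'}\,d\sigma'(\xi').
\]
Define
\[
q(\xi,\xi')=\sum_{i\in I}q_i\xi_i\xi'_i,\qquad q_i=e^{\alpha_i(t)}/\Lambda .
\]
Note that $0<q_i\le1$ and $q_1=1$.

\begin{lemma}\label{spread}
Let $\kappa=\frac12\min(s,1)$. For all $E\in\mathbb R$ and $0<\eta\le1$,
\[
(\sigma\otimes\sigma')\{|q-E|\le\eta\}\ll\eta^{\kappa/2}.
\]
\end{lemma}

\begin{proof}
Fix a regular element $H_0$ of the Lie algebra of $A$, and let $Z=\sum_{i\in I}x_iZ_i$. Since $[Z,H_0]$ commutes with $Z$, we have $(\Ad n_x)H_0=H_0+[Z,H_0]$. Thus $\|\Ad n_x\|\gg1+|x|$. The same holds for $n'_{x'}$. By Lemma~\ref{coefficient}, the Fourier transforms of $\sigma$ and $\sigma'$ are $O((1+|x|)^{-\kappa})$.

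Let $e\in\mathbb R^I$ be a unit vector, let $E'\in\mathbb R$ and let $0<\varepsilon\le1$. Majorizing the indicator function of an interval by a Fej\'er kernel gives
\begin{equation}\label{slab}
\sigma\{|e\cdot\xi-E'|\le\varepsilon\}\ll\varepsilon\int_{-1/\varepsilon}^{1/\varepsilon}(1+|v|)^{-\kappa}dv\ll\varepsilon^\kappa ,
\end{equation}
and likewise for $\sigma'$. So the set $\{|\xi'_1|\le\eta^{1/2}\}$ has measure $O(\eta^{\kappa/2})$. For fixed $\xi'$ with $|\xi_1'|>\eta^{1/2}$, the condition $|q-E|\le\eta$ confines $\xi$ to a slab as in \eqref{slab} with $\varepsilon=\eta^{1/2}$. Fubini's theorem completes the proof.
\end{proof}

For $m\in C_c^\infty(\mathbb R^I\times\mathbb R^I)$ write $m(\xi,\xi')=\iint\widehat m(x,x')e^{i(x\cdot\xi+x'\cdot\xi')}dx\,dx'$, and put
\[
U[m]=\iint\widehat m(x,x')\,U^{x,x'}dx\,dx',\qquad
S(m)=\iint|\widehat m(x,x')|(1+|x|+|x'|)^{N_0}dx\,dx' .
\]
Here $N_0$ is a large constant depending only on $G$ and $\ell$. The function $U[m]$ is smooth on $X$.

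\begin{lemma}\label{model}
Uniformly in $t$ and $m$ we have
\begin{align}
\|U[m]\|^2&=\iint|m|^2\,d\sigma\,d\sigma'+O\big(\Lambda^{-\eta_0}S(m)^2\big),\label{isometry}\\
\big\|\Omega U[m]+2\Lambda\,U[qm]\big\|&\ll\Lambda^{1/2}S(m).\label{intertwine}
\end{align}
\end{lemma}

\begin{proof}
We regroup the four factors in the inner product:
\[
\int_XU^{x,x'}\,\overline{U^{y,y'}}\,dg=\int_X\phi(gg_t)\psi(g)\,dg,
\]
where $\phi(g)=u(gn_x)\overline{u(gn_y)}$ and $\psi(g)=\overline{u(gn'_{x'})}u(gn'_{y'})$. The $C^\ell$ norms of $\phi$ and $\psi$ are bounded by a polynomial in $x,y,x',y'$ which does not depend on $t$. Their integrals are $M(n_{x-y})$ and $\overline{M(n'_{x'-y'})}$. Apply Theorem~\ref{mixing} and integrate against $\widehat m(x,x')\overline{\widehat m(y,y')}$. This gives \eqref{isometry}.

For \eqref{intertwine} put $u_1(g)=u(gg_tn_x)$ and $u_2(g)=\overline{u(gn'_{x'})}$. Then
\[
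\Omega(u_1u_2)=(\Omega u_1)u_2+u_1(\Omega u_2)+2\sum_i(Z_iu_1)(Z^iu_2).
\]
The first two terms are bounded, because $\Omega$ commutes with right translations. Since $(\Ad g_t^{-1})Z_i=e^{\alpha_i(t)}Z_i$, we have
\[
Z_iu_1(g)=e^{\alpha_i(t)}\frac{d}{dv}\Big|_{v=0}u\big(gg_t\exp(vZ_i)n_x\big).
\]
For $i\in I$ this equals $e^{\alpha_i(t)}\partial u_1/\partial x_i$ by commutativity, and similarly $Z^iu_2=\partial u_2/\partial x'_i$. For $i\notin I$ we have $e^{\alpha_i(t)}\le\Lambda^{1/2}$. Therefore, uniformly on $X$,
\[
\Omega U^{x,x'}=2\Lambda\sum_{i\in I}q_i\frac{\partial^2U^{x,x'}}{\partial x_i\partial x'_i}+O\big(\Lambda^{1/2}(1+|x|+|x'|)^{N_0}\big).
\]
Now integrate against $\widehat m$ and integrate by parts. Since $\partial^2\widehat m/\partial x_i\partial x_i'$ is the transform of $-\xi_i\xi'_im$, we obtain \eqref{intertwine}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
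We may assume $t_1>0$. Put $E=-\omega_j/(2\Lambda)$. Applying $P_j$ in \eqref{intertwine}, we get
\begin{equation}\label{away}
\|P_jU[(q-E)m]\|\ll\Lambda^{-1/2}S(m).
\end{equation}
Choose $\chi_0\in C_c^\infty(\mathbb R^I\times\mathbb R^I)$ and $\chi\in C_c^\infty(-1,1)$, both with values in $[0,1]$ and equal to $1$ near the origin. For $0<\eta\le1$ define
\[
m_0=\chi_0(\eta\xi,\eta\xi'),\qquad m_1=m_0\,\chi\Big(\frac{q-E}\eta\Big),\qquad m_2=\frac{m_0-m_1}{q-E}.
\]
The functions $\chi(v)$ and $(1-\chi(v))/v$ have bounded derivatives of all orders, and the $m_i$ are supported in a ball of radius $O(1/\eta)$. Hence there is $N_1$ such that $S(m_1)+S(m_2)\ll\eta^{-N_1}$, uniformly in $E$ and $t$.

The function $\widehat m_0$ is a fixed Schwartz function of integral $1$, rescaled to width $\eta$. Also $U^{x,x'}-U_t\ll|x|+|x'|$, because the first derivatives of $u$ are bounded. So $\|U[m_0]-U_t\|\ll\eta$. We now write $m_0=m_1+(q-E)m_2$. We estimate the first summand by \eqref{isometry} and Lemma~\ref{spread}, and the second by \eqref{away}. The result is
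\[
\|P_jU_t\|\ll\eta+\eta^{\kappa/4}+\eta^{-N_1}\big(\Lambda^{-\eta_0/2}+\Lambda^{-1/2}\big).
\]
Taking $\eta=\Lambda^{-c}$ with $c>0$ small proves the proposition.
\end{proof}

\section{Estimates of triple products}

\subsection{Extension of spherical vectors}

Let $\lambda$ be unitary. Let $(\pi,\mathcal H)$ be the irreducible unitary representation of $G$ with a $K$-fixed unit vector $v$ such that $(\pi(g)v,v)=\varphi_\lambda(g)$. Define $v\colon D\to\mathcal H$ by $v(g0)=\pi(g)v$.

\begin{lemma}\label{norm}
There is a unique sesquiholomorphic map $\Phi_\lambda\colon D\times D\to\mathcal H$ with $\Phi_\lambda(z,z)=v(z)$. It satisfies $\Phi_\lambda(gz,gw)=\pi(g)\Phi_\lambda(z,w)$. For $\nu>2p-2$,
\begin{equation}\label{identity}
\int_D\|\Phi_\lambda(z,0)\|^2\,d\mu_\nu(z)=\frac1{B_\nu(\lambda)} .
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{berezin}, $B_\nu(\lambda)\neq0$. Define
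\[
\Phi_\lambda(z,w)=\frac1{B_\nu(\lambda)}\int_D\frac{h(z,w)^\nu}{h(z,\zeta)^\nu h(\zeta,w)^\nu}\,v(\zeta)\,d\mu_\nu(\zeta).
\]
This map is sesquiholomorphic, and it is equivariant by \eqref{h}. The vector $\int v(\zeta)\,d\mu_\nu(\zeta)$ is $K$-fixed, so it equals $B_\nu(\lambda)v$. Thus $\Phi_\lambda(0,0)=v$, and $\Phi_\lambda(z,z)=v(z)$ by equivariance. By uniqueness of sesquiholomorphic extensions, $\Phi_\lambda$ does not depend on $\nu$.

We have $B_\nu(\lambda)\Phi_\lambda(\cdot,0)=\Pi v$, where $\Pi$ is the orthogonal projection of $L^2(D,\mu_\nu;\mathcal H)$ onto the holomorphic maps. Put
\[
k(z,w)=h(z,z)^{\nu/2}h(w,w)^{\nu/2}h(z,w)^{-\nu},
\]
\[
\Psi(w,z,\zeta)=(v(\zeta),v(z))\,k(w,z)\,k(z,\zeta)\,k(\zeta,w).
\]
Then
\[
\|\Pi v\|^2=(\Pi v,v)=\gamma_\nu^2\iint\Psi(0,z,\zeta)\,d\mu(z)\,d\mu(\zeta).
\]
The integral converges absolutely, since $|k|\le1$ and $k(0,\cdot)\in L^1(\mu)$ for $\nu>2p-2$. The function $\Psi$ is $G$-invariant and $G$ is unimodular. Writing $\zeta=g0$ and substituting $g\mapsto g^{-1}$, we may therefore fix $\zeta=0$ and integrate over $(w,z)$ instead. By the mean value property, $\gamma_\nu\int k(0,w)k(w,z)\,d\mu(w)=k(0,z)$. Hence
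\[
\|\Pi v\|^2=\int_D(v,v(z))\,d\mu_\nu(z)=\overline{B_\nu(\lambda)} .
\]
So $B_\nu(\lambda)>0$ and \eqref{identity} holds.
\end{proof}

For $t\in\mathbb C^r$ with all $|\im t_k|<\pi/4$ we have $z_t\in D$. The map $V(t)=\Phi_\lambda(z_t,z_{\overline t})$ is holomorphic, and it equals $\pi(g_t)v$ for real $t$. Therefore $\varphi_\lambda(t)$ extends holomorphically to the tube $\{|\im t_k|<\pi/2\}$, and
\begin{equation}\label{continuation}
\varphi_\lambda(t-\overline{t'})=(V(t),V(t')),\qquad |\varphi_\lambda(t)|\le\varphi_\lambda(i\im t).
\end{equation}
For $t\in\mathcal C$ put $N_\lambda(t)=\|\Phi_\lambda(z_t,0)\|^2$, and define $y_k\in[0,\pi/4)$ by $\tan y_k=\tanh(t_k/2)$. Equivalently,
\begin{equation}\label{y}
\frac\pi2-2y_k=2\arctan e^{-t_k},\qquad\cos2y_k=\frac1{\cosh t_k}.
\end{equation}
A product of M\"obius transformations of the maximal polydisc carries $(z_t,0)$ to $(z_{iy},z_{-iy})$, and it is induced by an element of $G$. Thus
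\begin{equation}\label{N}
N_\lambda(t)=\|V(iy)\|^2=\varphi_\lambda(2iy).
\end{equation}

\begin{lemma}\label{growth}
The function $N_\lambda$ is nondecreasing in each $t_k$, and for $t\in\mathcal C$,
\[
N_\lambda(t)\le\exp\Big(\sum_k\tau_k(\pi-2e^{-t_k})\Big)\,N_0(t).
\]
Here $N_0(t)$ is the function attached to $\lambda=0$.
\end{lemma}

\begin{proof}
The function $\|V\|^2$ is plurisubharmonic and depends only on the imaginary part of its argument. So $y\mapsto\varphi_\lambda(2iy)$ is convex. It is even in each $y_k$ by $W$-invariance, which gives the first claim.

Continue \eqref{addition} analytically to $g=g_{iy}$ and $g'=g_{-iy}$. Since $\mathsf A(kg_{-iy})=\overline{\mathsf A(kg_{iy})}$, we obtain, as in \cite{KS},
\[
\varphi_\lambda(2iy)=\int_Ke^{2\langle\rho,\re\mathsf A(kg_{iy})\rangle-4\langle\lambda,\im\mathsf A(kg_{iy})\rangle}\,dk .
\]
By Theorem~\ref{convexity} and the rearrangement inequality, $|\langle\re\lambda,\im\mathsf A(kg_{iy})\rangle|\le\sum_l\tau_ly_l$. Finally $4y_l\le\pi-2e^{-t_l}$ by \eqref{y}.
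\end{proof}

We apply this to $\mathcal H=\mathcal H_j$ and $v=\phi_j$.

\begin{lemma}\label{expansion}
For $t\in\mathcal C$ we have
\[
|c_j|^2N_{\lambda_j}(t)=h(z_t,z_t)^{-s}\|P_jU_t\|^2,\qquad \sum_j\|P_jU_t\|^2=\|U_t\|^2 .
\]
\end{lemma}

\begin{proof}
Put $F_{z,w}(g)=F(gz,gw)$. This is a sesquiholomorphic map from $D\times D$ to $L^2(X)$. For $z=w$ it lies in $\bigoplus_j\mathcal H_j$ and satisfies $P_jF_{z,w}=c_j\Phi_{\lambda_j}(z,w)$. By uniqueness, both statements hold for all $z,w$. Take $(z,w)=(z_t,0)$ and use \eqref{uF}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Fix $\nu>\max(2p-2,\,s+p-1)$ and $0<\epsilon<1$. Put
\[
\beta_k=2\nu-2s-2\rho_k>0,\qquad
\mathcal S_j=\{t\in\mathcal C:e^{t_k}\ge\tau_{j,k}T_j^{-\epsilon}\text{ for all }k\}.
\]

\begin{lemma}\label{reduction}
For all but finitely many $j$,
\[
C_j\ll\prod_k\tau_{j,k}^{2\nu-2s}\int_{\mathcal S_j}\|P_jU_t\|^2e^{-\sum_k\beta_kt_k}\,dt .
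\]
\end{lemma}

\begin{proof}
Write \eqref{identity} for $\lambda=\lambda_j$ in the polar coordinates \eqref{polar}. If $t\in\mathcal C\setminus\mathcal S_j$, then $\tau_{j,k}e^{-t_k}>T_j^\epsilon$ for some $k$. By Lemma~\ref{growth} and \eqref{identity} for $\lambda=0$, these $t$ contribute at most
\[
B_\nu(0)^{-1}\exp\Big(\pi\sum_k\tau_{j,k}-2T_j^\epsilon\Big).
\]
By \eqref{stirling} this is less than $\frac12B_\nu(\lambda_j)^{-1}$ when $T_j$ is large. For such $j$,
\[
B_\nu(\lambda_j)^{-1}\ll\int_{\mathcal S_j}N_{\lambda_j}(t)\,e^{\sum_k(2\rho_k-2\nu)t_k}\,dt .
\]
Multiply by $|c_j|^2$ and apply Lemma~\ref{expansion}. By \eqref{Cj} and \eqref{stirling}, the left side becomes $\asymp C_j\prod_k\tau_{j,k}^{2s-2\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
On $\mathcal S_j$ we have $e^{t_1}\ge T_j^{1-\epsilon}$. So $\|P_jU_t\|^2\ll T_j^{-\delta_0(1-\epsilon)}$ there, by Proposition~\ref{key}. Moreover
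\[
\int_{\mathcal S_j}e^{-\sum\beta_kt_k}dt\ll\prod_k(\tau_{j,k}T_j^{-\epsilon})^{-\beta_k}.
\]
Lemma~\ref{reduction} now gives
\[
C_j\ll T_j^{-\delta_0(1-\epsilon)+2r\nu\epsilon}\prod_k\tau_{j,k}^{2\rho_k}.
\]
For small $\epsilon$ this proves the theorem with $\delta=\delta_0/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mean}]
If $R_k\le\tau_{j,k}<2R_k$ for all $k$, then $\mathcal S_j$ lies in $\{t\in\mathcal C:e^{t_k}\ge R_k(2R_1)^{-\epsilon}\text{ for all }k\}$. We sum the estimate of Lemma~\ref{reduction} over these $j$ and use $\sum_j\|P_jU_t\|^2\ll1$. After renaming $\epsilon$, this is the first assertion. Summing over dyadic boxes gives $\sum_{T_j\le T}C_j\ll T^{2n+\epsilon}$.

Now let $s>2p-2$ and $t=(\log T,\dots,\log T)$. By Theorem~\ref{mixing}, $\|U_t\|^2\to M(1)^2>0$ as $T\to\infty$. Thus Lemma~\ref{expansion} gives, for large $T$,
\begin{equation}\label{lower}
\sum_j|c_j|^2N_{\lambda_j}(t)\gg T^{2rs}.
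\end{equation}
By \eqref{polar}, the set of $kz_{t'}$ with $k\in K$, $t'\in\mathcal C$ and $t'_r\ge\log T$ has $\mu_s$-measure $\gg T^{2n-2rs}$. By monotonicity of $N_\lambda$ and \eqref{identity} with $\nu=s$, we get $N_\lambda(t)\ll T^{2rs-2n}/B_s(\lambda)$ for all unitary $\lambda$. Hence the $j$-th term of \eqref{lower} is $O(T^{2rs-2n}C_j)$. By Lemma~\ref{growth} it is also $O\big((TT_j)^{2rs}e^{-2T_j/T}C_j\big)$. So the terms with $T_j>T^{1+\epsilon}$ contribute $O(1)$, by the upper bound just proved. We conclude that $\sum_{T_j\le T^{1+\epsilon}}C_j\gg T^{2n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{ball}}

From now on $D=\mathbb B^n$ and $s\ge1$. We may take $\lambda_j\in[0,\infty)\cup i(0,n/2]$, and
\[
\varphi_\lambda(t)={}_2F_1\Big(\frac n2+i\lambda,\frac n2-i\lambda;n;-\sinh^2t\Big).
\]
We call $j$ \emph{large} if $\lambda_j$ is real and $\lambda_j\ge1$. All but finitely many $j$ are large. For large $j$ put
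\[
w_j=|c_j|^2\lambda_j^{1/2-n}e^{\pi\lambda_j}\asymp C_j\lambda_j^{2s-2n-1/2}.
\]
Sums involving $w_j$ run over large $j$ only. By Proposition~\ref{mean},
\begin{equation}\label{dyadic}
\sum_{R\le\lambda_j<2R}w_j\ll R^{2s-1/2+\epsilon}\qquad(R\ge1).
\end{equation}

\begin{lemma}\label{crossing}
The series $\mathcal G(t)=\sum_j|c_j|^2\varphi_{\lambda_j}(t)$ converges locally uniformly for $|\im t|<\pi/2$. For $0<\re\zeta<\pi$,
\[
\mathcal G\Big(i\Big(\frac\pi2-\zeta\Big)\Big)=(\sin\zeta)^{-2s}\,\mathcal G\Big(\log\cot\frac\zeta2\Big).
\]
\end{lemma}

\begin{proof}
Convergence follows from \eqref{continuation}, \eqref{N} and Lemmas~\ref{growth} and~\ref{expansion}. For real $t\ge0$, Parseval's identity gives
\[
\mathcal G(t)=\int_X|u(gg_t)|^2|u(g)|^2dg=\|U_t\|^2 .
\]
On the other hand, $\mathcal G(2iy)=(\cosh t)^{2s}\|U_t\|^2$ by \eqref{N} and Lemma~\ref{expansion}. Put $\zeta=\pi/2-2y$. By \eqref{y} we have $t=\log\cot(\zeta/2)$ and $\cosh t=1/\sin\zeta$. This proves the identity for real $\zeta\in(0,\pi/2]$. Both sides are holomorphic in the strip, because $\cot(\zeta/2)$ has positive real part there.
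\end{proof}

We need the classical expansion of $\varphi_\lambda$ at infinity, with an error term that is uniform in complex $t$.

\begin{lemma}\label{jost}
Let $\lambda\ge1$, $\re t>0$ and $|\im t|<\pi/2$. Then
\[
(\sinh t)^{n-1/2}(\cosh t)^{1/2}\varphi_\lambda(t)=\sum_\pm\mathbf c(\pm\lambda)e^{\pm2i\lambda t}\big(1+E_\pm(t)\big),
\]
where
\[
\mathbf c(\pm\lambda)=\frac{\Gamma(n)}{2\sqrt\pi}(\pm i\lambda)^{1/2-n}\big(1+O(\lambda^{-1})\big),\qquad
|E_\pm(t)|\le\exp\Big(\frac1{2\lambda}\int_0^\infty|Q(t+v)|\,dv\Big)-1,
\]
and $Q(t)=(n-\frac12)(n-\frac32)\sinh^{-2}t+\frac14\cosh^{-2}t$. Moreover, for $0\le v<\pi/2$,
\begin{equation}\label{euler}
\varphi_\lambda(iv)\ll\lambda^{1-n}e^{\pi\lambda}\log\frac2{\cos v}.
\end{equation}
\end{lemma}

\begin{proof}
By the hypergeometric equation, the left side of the first formula solves $\psi''+4\lambda^2\psi=Q\psi$. Two solutions in $\{\re t>0\}$ are obtained by iterating the Volterra equations
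\[
\psi_\pm(t)=e^{\pm2i\lambda t}+\int_0^\infty\frac{\sin2\lambda v}{2\lambda}\,Q(t+v)\psi_\pm(t+v)\,dv .
\]
They have the form $e^{\pm2i\lambda t}(1+E_\pm)$ with the stated bound. The behavior of ${}_2F_1$ at infinity identifies the coefficients as
\[
\mathbf c(\lambda)=\frac{4^{-i\lambda}\Gamma(n)\Gamma(2i\lambda)}{\Gamma(\frac n2+i\lambda)^2}
=\frac{\Gamma(n)}{2\sqrt\pi}\,\frac{\Gamma(i\lambda)\Gamma(\frac12+i\lambda)}{\Gamma(\frac n2+i\lambda)^2},
\]
and Stirling's formula gives their asymptotics. For \eqref{euler}, put $x=\cos^2v$. Euler's integral gives
\[
|\varphi_\lambda(iv)|\le\frac{\Gamma(n)}{|\Gamma(\frac n2+i\lambda)|^2}\int_0^\infty\frac{y^{n/2-1}\,dy}{(1+y)^{n/2}(1+xy)^{n/2}},
\]
and the integral is $O(\log(2/x))$.
\end{proof}

We may assume that $T$ is large, so that $H$ is large as well. Choose an even real function $\beta\in C_c^\infty(-1,1)$ such that $\widetilde\beta(x)=\int\beta(\theta)e^{-ix\theta}d\theta$ is nonnegative on $\mathbb R$ and at least $1$ on $[-2,2]$. For $\theta>0$ put
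\[
\zeta=\frac1T+i\theta,\qquad Y(\zeta)=(\sin\zeta)^{1/2}(\cos\zeta)^{n-1/2},
\]
and define
\[
\mathcal I=2\re\Big(H\int_0^{1/H}\beta(H\theta)\,e^{2iT\theta}\,Y(\zeta)\,\mathcal G\Big(i\Big(\frac\pi2-\zeta\Big)\Big)d\theta\Big).
\]
We evaluate $\mathcal I$ from each side of Lemma~\ref{crossing}.

\begin{lemma}\label{direct}
We have
\[
\mathcal I=\frac{\Gamma(n)}{2\sqrt\pi}\sum_jw_je^{-2\lambda_j/T}\,\widetilde\beta\Big(\frac{2(\lambda_j-T)}H\Big)+O\big(HT^{2s-3/2+\epsilon}\big).
\]
\end{lemma}

\begin{proof}
Let $t=i(\pi/2-\zeta)$. Then $\re t=\theta$, $\cosh t=\sin\zeta$, $\sinh t=i\cos\zeta$, and $\int_0^\infty|Q(t+v)|dv\ll|\zeta|^{-1}$. We claim that for $\lambda\ge1$,
\begin{equation}\label{near}
Y(\zeta)\varphi_\lambda(t)=\frac{\Gamma(n)}{2\sqrt\pi}\lambda^{1/2-n}e^{\pi\lambda}e^{-2\lambda\zeta}\Big(1+O\Big(\frac{\log T}{\lambda|\zeta|}\Big)\Big).
\end{equation}
If $\lambda|\zeta|\ge1$, this follows from Lemma~\ref{jost}. Indeed $e^{-2i\lambda t}=e^{\pi\lambda-2\lambda\zeta}$, the powers of $i$ cancel, and the term with $e^{2i\lambda t}$ is exponentially smaller. If $\lambda|\zeta|\le1$, then $|e^{-2\lambda\zeta}|\asymp1$. In this case \eqref{continuation} and \eqref{euler} bound the left side by $O\big(\lambda^{1/2-n}e^{\pi\lambda}(\lambda|\zeta|)^{1/2}\log T\big)$, so \eqref{near} holds again.

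The main term of \eqref{near} gives the sum in the statement. By \eqref{dyadic}, the error term contributes
\[
\ll H\log^2T\sum_jw_j\lambda_j^{-1}e^{-2\lambda_j/T}\ll HT^{2s-3/2+2\epsilon}.
\]
For each of the finitely many remaining $j$, the function $\varphi_{\lambda_j}(t)$ has at most a logarithmic singularity at $\zeta=0$. So these $j$ contribute $O(1)$.
\end{proof}

\begin{lemma}\label{dual}
We have $\mathcal I\ll HT^{2s-3/2}+T^{2s-1+\epsilon}H^{1/2-n}$.
\end{lemma}

\begin{proof}
Put $t^*=\log\cot(\zeta/2)$. Then $\re t^*\ge1$, $\cosh t^*=1/\sin\zeta$ and $\sinh t^*=\cot\zeta$. Moreover
\[
\im t^*=-\frac\pi2+\vartheta(\theta),\qquad\vartheta(\theta)=\arctan\frac{\sin(1/T)}{\sinh\theta}\asymp\frac1{1+T\theta}.
\]
By Lemma~\ref{crossing}, we have to integrate the series $\sum_j|c_j|^2Y(\zeta)(\sin\zeta)^{-2s}\varphi_{\lambda_j}(t^*)$ against $H\beta(H\theta)e^{2iT\theta}$. For $\lambda\ge1$, Lemma~\ref{jost} gives
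\begin{equation}\label{far}
Y(\zeta)(\sin\zeta)^{-2s}\varphi_\lambda(t^*)
=(\sin\zeta)^{n+1/2-2s}\,\mathbf c(\lambda)e^{2i\lambda t^*}\big(1+O(\lambda^{-1})\big)+O\big(|\zeta|^{1/2-2s}\big).
\end{equation}
If $j$ is not large, then $\varphi_{\lambda_j}(t^*)$ is bounded: either it is constant, or both exponents $n/2\pm i\lambda_j$ of the hypergeometric function at infinity have positive real part. Since $\sum|c_j|^2<\infty$, these $j$ and the last term of \eqref{far} together contribute
\[
\ll H\int_0^\infty|\zeta|^{1/2-2s}d\theta\ll HT^{2s-3/2}.
\]

It remains to treat the first term of \eqref{far}. We have
\[
|c_j|^2\big|\mathbf c(\lambda_j)e^{2i\lambda_jt^*}\big|\asymp w_je^{-2\lambda_j\vartheta(\theta)}.
\]
On the range $\theta\le2/T$ we have $\vartheta\gg1$, so this range contributes $O(HT^{2s-n-3/2})$. We divide the rest into intervals contained in $[\Theta,2\Theta]$, with dyadic $\Theta\in[2/T,1/H]$. On such an interval the phase $\psi(\theta)=2T\theta+2\lambda_j\re t^*$ satisfies
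\[
\psi''(\theta)=-2\lambda_j\re\frac{\cos\zeta}{\sin^2\zeta}
=2\lambda_j\Big(\frac{\theta^2-T^{-2}}{|\zeta|^4}+O(1)\Big)\asymp\frac{\lambda_j}{\Theta^2}.
\]
The amplitude is $\beta(H\theta)(\sin\zeta)^{n+1/2-2s}e^{-2\lambda_j\vartheta(\theta)}$. As $\vartheta$ is monotone, its supremum and its total variation are $O\big(\Theta^{n+1/2-2s}e^{-c\lambda_j/(T\Theta)}\big)$ for some $c>0$. By van der Corput's second derivative test \cite[Chapter VIII, \S1.2]{Stein}, the contribution of $j$ and $\Theta$ is
\[
\ll H\,\Theta^{n+3/2-2s}\,w_j\lambda_j^{-1/2}e^{-c\lambda_j/(T\Theta)}.
\]
The error $O(\lambda^{-1})$ in \eqref{far} obeys the same bound after taking absolute values. By \eqref{dyadic}, the sum over $j$ is
\[
\ll H\,\Theta^{n+3/2-2s}(T\Theta)^{2s-1+\epsilon}\ll HT^{2s-1+\epsilon}\Theta^{n+1/2}.
\]
Summing over dyadic $\Theta\le1/H$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}]
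All terms of the sum in Lemma~\ref{direct} are nonnegative. Keeping only those with $|\lambda_j-T|\le H$ and using Lemma~\ref{dual}, we obtain
\[
\sum_{T-H\le\lambda_j\le T+H}w_j\ll T^{2s-3/2+\epsilon}\big(H+T^{1/2}H^{1/2-n}\big).
\]
For $H\ge T^{1/(2n+1)}$ we have $T^{1/2}H^{1/2-n}\le H$. Since $C_j\asymp w_jT^{2n+1/2-2s}$ in this range, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adve}
Adve, Anshul; Bonifacio, James; Kravchuk, Petr; Maz\'a\v c, Dalimil; Pal, Sridip; Radcliffe, Alex; Rogelberg, Gordon {\it Weyl bound for trilinear periods via conformal bootstrap}. Preprint, 2025.

\bibitem{BR1}
Bernstein, Joseph; Reznikov, Andre {\it Analytic continuation of representations and estimates of automorphic forms}. Ann. of Math. (2) 150 (1999), 329--352.

\bibitem{BR2}
Bernstein, Joseph; Reznikov, Andre {\it Estimates of automorphic functions}. Mosc. Math. J. 4 (2004), 19--37.

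\bibitem{BR3}
Bernstein, Joseph; Reznikov, Andre {\it Subconvexity bounds for triple $L$-functions and representation theory}. Ann. of Math. (2) 172 (2010), 1679--1718.

\bibitem{BJN}
Blomer, Valentin; Jana, Subhajit; Nelson, Paul D. {\it The Weyl bound for triple product $L$-functions}. Duke Math. J. 172 (2023), 1173--1234.

\bibitem{FK}
Faraut, Jacques; Kor\'anyi, Adam {\it Function spaces and reproducing kernels on bounded symmetric domains}. J. Funct. Anal. 88 (1990), 64--89.

\bibitem{GK}
Gindikin, Simon; Kr\"otz, Bernhard {\it Invariant Stein domains in Stein symmetric spaces and a nonlinear complex convexity theorem}. Int. Math. Res. Not. 2002, no. 18, 959--971.

\bibitem{Good}
Good, Anton {\it Cusp forms and eigenfunctions of the Laplacian}. Math. Ann. 255 (1981), 523--548.

\bibitem{Helgason}
Helgason, Sigurdur {\it Groups and geometric analysis}. Academic Press, Orlando, FL, 1984.

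\bibitem{KM}
Kleinbock, Dmitry Y.; Margulis, Gregory A. {\it Logarithm laws for flows on homogeneous spaces}. Invent. Math. 138 (1999), 451--494.

\bibitem{KMP}
Kravchuk, Petr; Maz\'a\v c, Dalimil; Pal, Sridip {\it Automorphic spectra and the conformal bootstrap}. Comm. Amer. Math. Soc. 4 (2024), 1--63.

\bibitem{KS}
Kr\"otz, Bernhard; Stanton, Robert J. {\it Holomorphic extensions of representations. I. Automorphic functions}. Ann. of Math. (2) 159 (2004), 641--724.

\bibitem{MV}
Michel, Philippe; Venkatesh, Akshay {\it The subconvexity problem for $\mathrm{GL}_2$}. Publ. Math. Inst. Hautes \'Etudes Sci. 111 (2010), 171--271.

\bibitem{Nelson}
Nelson, Paul D. {\it Spectral aspect subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$}. Invent. Math. 232 (2023), 1273--1438.

\bibitem{Sarnak}
Sarnak, Peter {\it Integrals of products of eigenfunctions}. Internat. Math. Res. Notices 1994, no. 6, 251--260.

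\bibitem{Stein}
Stein, Elias M. {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}. Princeton University Press, Princeton, NJ, 1993.

\bibitem{UU}
Unterberger, Andr\'e; Upmeier, Harald {\it The Berezin transform and invariant differential operators}. Comm. Math. Phys. 164 (1994), 563--597.

\bibitem{Venkatesh}
Venkatesh, Akshay {\it Sparse equidistribution problems, period bounds and subconvexity}. Ann. of Math. (2) 172 (2010), 989--1094.

\bibitem{Watson}
Watson, Thomas C. {\it Rankin triple products and quantum chaos}. Ph.D. thesis, Princeton University, 2002.

\end{thebibliography}
\end{document}
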